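\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{rem*}{Remark}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\KK{\mathbb{K}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathbb{F}}
\def\E{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\M{\mathcal{M}}
\def\UU{\mathbf{U}}
\def\St{\mathrm{St}}
\def\Tor{\mathrm{Tor}}
\def\sd{\mathrm{sd}}

\begin{document}

\title[Indefinite unitary groups made discrete]{Gram matrices and the homology of indefinite unitary groups made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

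\begin{abstract}
We prove Milnor's isomorphism conjecture for $O(p,q)$, $U(p,q)$ and $Sp(p,q)$ in all degrees below $p+q$, whatever the signature. It follows that in any given degree the conjecture holds for all but finitely many simple Lie groups, up to local isomorphism. The main step is an integral description of the homology of these groups for $p$ fixed and $q$ infinite.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a Lie group with finitely many components, and $G^{\delta}$ the same group with the discrete topology. The comparison map
\begin{equation}\label{eq:milnor}
H_{*}(BG^{\delta};\FF_{\ell})\longrightarrow H_{*}(BG;\FF_{\ell})
\end{equation}
was conjectured by Milnor \cite{Mi}, following Friedlander, to be an isomorphism for every prime $\ell$. He proved that it is surjective, settled the solvable case, and reduced the question to simple groups.\footnote{A proof of the full conjecture is claimed in the preprint \cite{Am}. Later work such as \cite{GKR2} treats the conjecture as open, and we make no use of that preprint.} The stable form of the conjecture was proved by Suslin \cite{Su} for the linear groups, and by Karoubi \cite{Ka1,Ka2} for the isometry groups of hyperbolic forms. Homological stability then gives it in a range of degrees which grows with the real rank. For $O(p,q)$, $U(p,q)$ and $Sp(p,q)$, that range is roughly $\min(p,q)$ \cite{Es,SW}.

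These results say little about the families in which $\min(p,q)$ stays bounded. For such families there is the work of Sah \cite{Sa} on stability, the computations in degrees at most $3$ in \cite{Sa,DPS}, and the comparison of $O(n)$ with the isometry group of real hyperbolic $n$-space in \cite{Sa,BBD}.

\subsection*{Summary}

Our aim is to remove the dependence on the real rank. Theorem \ref{thm:main} states that, for all $p,q\geq0$ and every prime $\ell$,
\begin{equation}\label{eq:main}
\begin{gathered}
\text{the map \eqref{eq:milnor} is an isomorphism in degrees }<p+q\\
\text{for }G=O(p,q),\ U(p,q)\text{ and }Sp(p,q).
\end{gathered}
\end{equation}
For $p=q$ this roughly doubles the range quoted above. For fixed $p$, it gives a range tending to infinity with $q$. The identity component of $O(p,q)$ is covered in degrees $\leq\frac{2}{3}(p+q-1)$. In the remaining infinite families of simple Lie groups the real rank tends to infinity, and so the stable form of the conjecture is settled in general: \emph{in each degree, only finitely many simple Lie algebras can give counterexamples} (Theorem \ref{thm:finite}). We prove nothing beyond these ranges, and the full conjecture remains open.

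The proof has two parts. In $\S\S$2--3 we fix $p$, let $q\to\infty$, and show that the positive directions contribute to the homology of the discrete group through the classifying space of the \emph{compact Lie group} $O(p)$, $U(p)$ or $Sp(p)$ (Theorem \ref{thm:stable}). This holds with integer coefficients. When the negative part is a Hilbert space, nothing else survives, and the comparison map is an isomorphism on integral homology (Theorem \ref{thm:pontryagin}). In $\S4$ we descend from $q=\infty$ and $p=\infty$ simultaneously.

For the descent we use the description of bar constructions by splitting complexes, due to Galatius, Kupers and Randal-Williams \cite{GKR1}. We also use the principle that vanishing of Steinberg coinvariants leads to a stable range of slope one (see \cite{KMP}). Complexes of point configurations and circumcentric subdivision were applied to these groups by Sah \cite{Sa}; see also \cite{Du}.

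\subsection*{Some motivation}

It is perhaps surprising that a discrete group should see the topology of $BO(p)$ integrally. A flat $O(p)$-bundle on a simplicial complex is given by matrices $g_{ij}\in O(p)$ with $g_{ij}g_{jk}=g_{ik}$, and these equations force its rational Pontryagin classes to vanish. Now attach to each $k$-simplex the symmetric block matrix
\begin{equation}\label{eq:cocycle}
\gamma_{ii}=1,\qquad\gamma_{ij}=2g_{ij}\quad(i\neq j).
\end{equation}
Its eigenvalues are $2k+1$, with multiplicity $p$, and $-1$. So it is the Gram matrix of $k+1$ positive $p$-frames in a space of signature $(p,kp)$.

Having this signature is an \emph{open} condition. It persists if the cocycle equations hold only approximately, and every vector bundle on a finite complex has an approximate cocycle on a fine enough triangulation. Thus the orbits of $O(p,\infty)$ on tuples of frames can describe arbitrary $O(p)$-bundles. The content of $\S2$ is that the homology of these orbit spaces, assembled over all $k$, is unchanged when their topology is forgotten.

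\begin{rem*}
Throughout, $\KK$ is $\RR$, $\CC$ or $\HH$, with its standard involution. The Hermitian space $\KK^{p,q}$ has an orthogonal basis $e_{1},\ldots,e_{p},f_{1},\ldots,f_{q}$ with $\langle e_{i},e_{i}\rangle=1$ and $\langle f_{j},f_{j}\rangle=-1$. Its isometry group is $\UU(p,q)$, and $\UU(n)$ is the compact group in dimension $n$. An index $\infty$ denotes the increasing union, with the direct limit topology. We fix a prime $\ell$, put $\FF:=\FF_{\ell}$, and write
\[
\E_{d}(G):=H_{d}(BG,BG^{\delta};\FF)
\]
for the homology of the mapping cone. When the coefficients are twisted by a character $\chi:\pi_{0}G\to\{\pm1\}$, we write $\E_{d}(G;\chi)$. The realization of a semi-simplicial space is denoted by $\|\cdot\|$.
\end{rem*}

\section{A complex of Gram matrices}\label{sec:gram}

Fix $p\geq1$.

\begin{defn}
Let $\Gamma_{k}$ be the space of Hermitian matrices $\gamma=(\gamma_{ij})_{0\leq i,j\leq k}$ over $\KK$, with blocks $\gamma_{ij}$ of size $p\times p$, such that
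\begin{itemize}
\item each $\gamma_{ii}$ is positive definite; and
\item $\gamma$ is invertible and has exactly $p$ positive eigenvalues.
\end{itemize}
The $i$-th face of $\gamma$ is obtained by deleting the $i$-th block row and column.
\end{defn}

In a nondegenerate Hermitian space, the orthogonal complement of a maximal positive subspace is negative definite. Hence a subspace containing a maximal positive subspace is nondegenerate, with the same positive index. So the faces of $\gamma$ lie in $\Gamma_{k-1}$, and $\Gamma_{\bullet}$ is a semi-simplicial space. Each $\Gamma_{k}$ is open in a real vector space, and the face maps are linear. We write $\Gamma_{\bullet}^{\delta}$ for the underlying semi-simplicial set.

For $\gamma,\gamma'\in\Gamma_{k}$ and a real number $\epsilon>0$, regarded as a scalar matrix, set
\[
D_{\epsilon}(\gamma,\gamma'):=\begin{pmatrix}\gamma & \gamma+\epsilon\\ \gamma+\epsilon & \gamma'\end{pmatrix}.
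\]

\begin{lem}\label{lem:double}
Let $L\subset\Gamma_{k}$ be compact. For every sufficiently small $\epsilon>0$ there is an $\eta>0$ such that $D_{\epsilon}(\gamma,\gamma')\in\Gamma_{2k+1}$ whenever $\gamma,\gamma'\in L$ are at distance less than $\eta$.
\end{lem}

\begin{proof}
The matrix $D_{\epsilon}(\gamma,\gamma)$ has positive definite diagonal blocks and is unitarily conjugate to $\mathrm{diag}(2\gamma+\epsilon,-\epsilon)$. If $\epsilon$ is smaller than the absolute values of all eigenvalues of all $\gamma\in L$, then $2\gamma+\epsilon$ has the same signature as $\gamma$. Hence $D_{\epsilon}(\gamma,\gamma)\in\Gamma_{2k+1}$. The lemma follows because $L$ is compact and $\Gamma_{2k+1}$ is open.
\end{proof}

\begin{prop}\label{prop:discrete}
The map $\|\Gamma_{\bullet}^{\delta}\|\to\|\Gamma_{\bullet}\|$ induces an isomorphism on homology with coefficients in any local system on the target.
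\end{prop}

\begin{proof}
Let $\Gamma_{k,l}$ be the set of affine maps $\Delta^{l}\to\Gamma_{k}$. Since the faces of $\Gamma_{\bullet}$ are linear, these sets form a bi-semi-simplicial set. Affine singular chains compute the homology of an open subset of a real vector space, with any local coefficients. Indeed, this is clear for convex sets, and the usual Mayer--Vietoris argument applies because barycentric subdivision preserves affine chains. Consequently the evaluation map $\|\Gamma_{\bullet,\bullet}\|\to\|\Gamma_{\bullet}\|$ is an isomorphism on homology with local coefficients.

It therefore suffices to show, for each fixed $l$, that the inclusion of the constant maps
\[
\imath:\|\Gamma_{\bullet}^{\delta}\|\longrightarrow\|\Gamma_{\bullet,l}\|
\]
is a weak equivalence. Evaluation at a vertex $u_{0}$ of $\Delta^{l}$ gives a retraction $r$. We claim that on any finite sub-semi-simplicial set $Y\subset\Gamma_{\bullet,l}$, the map $\imath r$ is homotopic to the inclusion. Granting this, $r$ is injective on $\pi_{0}$ and on all homotopy groups. As it is also split surjective, the proposition follows.

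For $g\in\Gamma_{k,l}$ and $s\in[0,1]$, put $g_{s}(u):=g((1-s)u+su_{0})$. Each $\phi_{s}:g\mapsto g_{s}$ is a semi-simplicial map, with $\phi_{0}=\mathrm{id}$ and $\phi_{1}=\imath r$. Apply Lemma \ref{lem:double} to the images of the finitely many simplices of $Y$, using one $\epsilon$ for all of them. For $|s-s'|$ below a fixed positive bound, and for every $g\in Y_{k}$, the map
\[
u\longmapsto D_{\epsilon}(g_{s}(u),g_{s'}(u))
\]
is then an element of $\Gamma_{2k+1,l}$. Label its vertices $0,\ldots,k,0',\ldots,k'$, and let $h_{j}(g)$ be its face with vertices $0,\ldots,j,j',\ldots,k'$.

Deleting the vertices $i$ and $i'$ gives the corresponding element for the $i$-th face of $g$. Moreover, the unprimed and primed faces are $g_{s}$ and $g_{s'}$. So the $h_{j}(g)$ define a map on the standard prism triangulation of $\|Y\|\times[0,1]$, which is a homotopy from $\phi_{s}$ to $\phi_{s'}$. Finitely many such homotopies lead from $\phi_{0}$ to $\phi_{1}$.
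\end{proof}

\section{Stable homology at fixed positive index}\label{sec:stable}

Put $G:=\UU(p,\infty)$, and regard $\UU(\infty)=\UU(0,\infty)$ as a subgroup of $G$.

\begin{thm}\label{thm:stable}
For each $p\geq1$ there are first-quadrant spectral sequences, with constant coefficients,
\begin{align}
E_{k,j}^{2}=H_{k}\bigl(B\UU(p);H_{j}(B\UU(\infty)^{\delta};\ZZ)\bigr) & \Longrightarrow H_{k+j}(B\UU(p,\infty)^{\delta};\ZZ),\label{eq:ss1}\\
E_{k,j}^{2}=H_{k}\bigl(B\UU(p);\E_{j}(\UU(\infty))\bigr) & \Longrightarrow\E_{k+j}(\UU(p,\infty)).\label{eq:ss2}
\end{align}
Here $\UU(p)$ carries its Lie group topology. The edge maps from the column $k=0$ are induced by $\UU(\infty)\subset G$.
\end{thm}

We first identify the coefficients which will occur. If $W$ is a negative definite space of countably infinite dimension, let $\UU(W)$ be the union of the isometry groups of its finite-dimensional subspaces. Each of these acts by the identity on the orthogonal complement.

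\begin{lem}\label{lem:canonical}
All isometric embeddings $W\to W'$ between two such spaces induce the same map $H_{*}(B\UU(W)^{\delta};\ZZ)\to H_{*}(B\UU(W')^{\delta};\ZZ)$, and this map is an isomorphism. The same holds for $\E_{*}$.
\end{lem}

\begin{proof}
Every class comes from a finite-dimensional subspace of $W$. By Witt's theorem, two embeddings of that subspace differ by an element of $\UU(W')$, and inner automorphisms act trivially on homology. Finally, $W$ and $W'$ are isometric, so one of the embeddings is bijective.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:stable}}

$\underline{\text{Step 1}}:$ \emph{Frames.} A \emph{frame} is a $p$-tuple of vectors in $\KK^{p,\infty}$ with positive definite Gram matrix. Let $X_{k}$ be the space of $(k+1)$-tuples of frames whose $p(k+1)$ vectors are linearly independent. This is a semi-simplicial $G$-space. The span of such a tuple contains a maximal positive subspace, so taking Gram matrices gives a $G$-invariant map $X_{\bullet}\to\Gamma_{\bullet}$.

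The frame
\begin{equation}\label{eq:cone}
w^{(q)}:=(2e_{1}+f_{q+1},\ldots,2e_{p}+f_{q+p})
\end{equation}
spans a subspace meeting $\KK^{p,q}$ only in $0$. It therefore cones off the part of $X_{\bullet}$ lying in $\KK^{p,q}$. Hence $\|X_{\bullet}\|$ and $\|X_{\bullet}^{\delta}\|$ are both weakly contractible.

Gram--Schmidt orthonormalization turns a point of $X_{k}$ into $p$ positive unit vectors followed by $pk$ negative ones. The triangular change of basis depends only on the Gram matrix, and does so continuously. Together with Witt's theorem, this gives a $G$-homeomorphism
\begin{equation}\label{eq:orbits}
X_{k}\cong\Gamma_{k}\times G/G_{k},
\end{equation}
where $G_{k}\cong\UU(\infty)$ is the pointwise stabilizer of $\KK^{p,pk}$. The stabilizer of a general $x\in X_{k}$ is $\UU(x^{\perp})$.

\vspace{2mm}
$\underline{\text{Step 2}}:$ \emph{Three topologies.} Let $X_{k}^{\flat}$ be the disjoint union of the $G$-orbits in $X_{k}$, each with its own topology. Taking homotopy orbits gives maps of semi-simplicial spaces
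\[
P_{\bullet}:=(X_{\bullet}^{\delta})_{hG^{\delta}}\longrightarrow Z_{\bullet}:=(X_{\bullet}^{\flat})_{hG}\longrightarrow Q_{\bullet}:=(X_{\bullet})_{hG}.
\]
By Step 1, the composite realizes to $BG^{\delta}\to BG$ up to weak equivalence. By \eqref{eq:orbits}, in degree $k$ these maps are equivalent to
\begin{equation}\label{eq:levels}
\Gamma_{k}^{\delta}\times BG_{k}^{\delta}\longrightarrow\Gamma_{k}^{\delta}\times BG_{k}\longrightarrow\Gamma_{k}\times BG_{k}.
\end{equation}

Polar decomposition gives $BG\simeq B\UU(p)\times B\UU(\infty)$. Let $\nu:BG\to B\UU(\infty)$ be the second projection. Its restriction to each $BG_{k}$ is a weak equivalence. So $\nu$ and the Gram map define levelwise weak equivalences
\[
Q_{\bullet}\to\Gamma_{\bullet}\times B\UU(\infty),\qquad Z_{\bullet}\to\Gamma_{\bullet}^{\delta}\times B\UU(\infty).
\]
The first identifies $\|\Gamma_{\bullet}\|$ with the homotopy fiber of $\nu$, so that
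\begin{equation}\label{eq:BUp}
\|\Gamma_{\bullet}\|\simeq B\UU(p).
\end{equation}
Using both equivalences and Proposition \ref{prop:discrete}, we find that
\begin{equation}\label{eq:ZQ}
H_{*}(\|Z_{\bullet}\|;\mathcal{L})\overset{\cong}{\longrightarrow}H_{*}(BG;\mathcal{L})
\end{equation}
for every local system $\mathcal{L}$ on $BG$.

\vspace{2mm}
$\underline{\text{Step 3}}:$ \emph{The spectral sequences.} Filter $\|P_{\bullet}\|$ by skeleta. The term $E_{k,j}^{1}$ is the sum, over $\gamma\in\Gamma_{k}$, of the $j$-th homology of the stabilizer of a tuple with Gram matrix $\gamma$. The face maps act on these groups through isometric embeddings of orthogonal complements. Lemma \ref{lem:canonical} therefore gives
\[
E_{k,j}^{1}=\ZZ[\Gamma_{k}]\otimes H_{j}(B\UU(\infty)^{\delta};\ZZ),\qquad d^{1}=\partial\otimes1.
\]
By Proposition \ref{prop:discrete} and \eqref{eq:BUp}, the $E^{2}$-term is as in \eqref{eq:ss1}. The same argument for the pair $(\|Z_{\bullet}\|,\|P_{\bullet}\|)$ gives \eqref{eq:ss2}, the abutment being identified by \eqref{eq:ZQ}. The edge maps come from the stabilizer $G_{0}=\UU(\infty)$ of the vertex $(e_{1},\ldots,e_{p})$. \qed

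\vspace{2mm}
The following known result is the only input from $K$-theory in the proof of \eqref{eq:main}. It is obtained from the comparison of algebraic and topological $K$-theory with finite coefficients, for $\RR$ and $\CC$ \cite{Su} and for $\HH$ \cite{SY}, by Karoubi's passage to Hermitian $K$-theory \cite{Ka2}.

\begin{thm}[Suslin, Suslin--Yufryakov, Karoubi]\label{thm:karoubi}
For $\KK=\RR$, $\CC$ and $\HH$, one has $\E_{*}(\UU(\infty,\infty))=0$.
\end{thm}

When $\KK=\RR$, let $\chi_{+}$ [resp.\ $\chi_{-}$] be the character of $\pi_{0}O(p,q)$ given by the sign of the determinant of the upper left $p\times p$ [resp.\ lower right $q\times q$] block.

\begin{cor}\label{cor:stable}
For every $p\geq0$, we have $\E_{*}(\UU(p,\infty))=0$. If $\KK=\RR$, we also have $\E_{*}(O(p,\infty);\chi_{+})=0$.
\end{cor}

\begin{proof}
Suppose that $\E_{j}(\UU(\infty))\neq0$, with $j$ minimal. In \eqref{eq:ss2} the rows below the $j$-th vanish. So $\E_{j}(\UU(\infty))\to\E_{j}(\UU(p,\infty))$ is an isomorphism for every $p$. Letting $p\to\infty$ contradicts Theorem \ref{thm:karoubi}.

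Thus $\E_{*}(\UU(\infty))=0$, and the first map in \eqref{eq:levels} is an isomorphism on homology with coefficients in $\FF$. This remains true after twisting by $\chi_{+}$, which is trivial on $G_{k}$. Now realize and apply \eqref{eq:ZQ}.
\end{proof}

The coefficients in \eqref{eq:ss1} disappear if we complete the negative part. Let $\Pi_{p}$ be the Pontryagin space obtained from $\KK^{p,\infty}$ in this way. Let $\widehat{G}$ be the group of all its bounded invertible isometries, with the norm topology.

\begin{thm}\label{thm:pontryagin}
The map $B\widehat{G}^{\delta}\to B\widehat{G}$ is an isomorphism on integral homology, and $H_{*}(B\widehat{G}^{\delta};\ZZ)\cong H_{*}(B\UU(p);\ZZ)$.
\end{thm}

\begin{proof}
Define $X_{\bullet}$, $P_{\bullet}$ and $Q_{\bullet}$ as before, using $\Pi_{p}$ and $\widehat{G}$. On a compact set of tuples, the coordinates along $f_{q+1},\ldots,f_{q+p}$ tend uniformly to $0$ as $q\to\infty$. So the frame \eqref{eq:cone} cones off that set when $q$ is large, and both realizations of $X_{\bullet}$ are again weakly contractible.

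The decomposition \eqref{eq:orbits} still holds, but the stabilizer is now the full isometry group of an infinite-dimensional Hilbert space. This group is contractible in the norm topology \cite{Ku}, and acyclic as a discrete group \cite{HM}. Hence $\|Q_{\bullet}\|\to\|\Gamma_{\bullet}\|$ and $\|P_{\bullet}\|\to\|\Gamma_{\bullet}^{\delta}\|$ are homology isomorphisms. Proposition \ref{prop:discrete} and \eqref{eq:BUp} finish the proof.
\end{proof}

\begin{example}
Take $p=1$. For $\KK=\RR$, the group $\widehat{G}$ is the product of $\{\pm1\}$ with the isometry group of infinite-dimensional real hyperbolic space, and so the latter group is acyclic. For $\KK=\CC$ [resp.\ $\HH$], the discrete group $\widehat{G}^{\delta}$ has the integral homology of $\CC P^{\infty}$ [resp.\ $\HH P^{\infty}$].
\end{example}

\section{Milnor's conjecture below the dimension}\label{sec:range}

\begin{thm}\label{thm:main}
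Let $p,q\geq0$ and $n=p+q$.
\begin{enumerate}
\item[(a)] For $\KK=\RR$, $\CC$ and $\HH$, we have $\E_{d}(\UU(p,q))=0$ for $d\leq n$. In particular, \eqref{eq:milnor} is an isomorphism in degrees $<n$.
\item[(b)] For the identity component of $O(p,q)$, we have $\E_{d}(SO_{0}(p,q))=0$ for $3d\leq2n+1$. If $\ell=2$, this holds for $d\leq n$.
\end{enumerate}
\end{thm}

The proof needs one further geometric fact. Let $V$ be a nondegenerate Hermitian space of signature $(p,q)$ and dimension $n\geq1$. Write $\cP(V)$ for the order complex of its proper nonzero nondegenerate subspaces, and set $\St(V):=\widetilde{H}_{n-2}(\cP(V);\ZZ)$.

\begin{prop}\label{prop:steinberg}
\emph{(a)} The reduced homology of $\cP(V)$ is concentrated in degree $n-2$.

\emph{(b)} The coinvariants $\St(V)_{\UU(V)}$ vanish unless $p,q\leq1$, and in that case they are cyclic.
\end{prop}

We prove this in the appendix to this section. Results of type (a) are well known; compare \cite{DGM}.

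\subsection*{Two graded algebras}

Identify $\KK^{p,q}\oplus\KK^{p',q'}$ with $\KK^{p+p',q+q'}$ by concatenating the positive bases and the negative bases separately. This makes $\M:=\coprod_{p,q}B\UU(p,q)$ and its discrete counterpart $\M^{\delta}$ into strictly associative monoids. We treat two cases together:
\begin{itemize}
\item the \emph{untwisted case}, where $\chi=1$; and
\item the \emph{twisted case}, where $\KK=\RR$, $\ell$ is odd, and $\chi$ is one of $\chi_{+}$, $\chi_{-}$, $\chi_{+}\chi_{-}$.
\end{itemize}
As $\chi$ is multiplicative under direct sums, normalized chains with coefficients in $\FF^{\chi}$ give a map of dg algebras
\[
S:=C_{*}(\M^{\delta};\FF^{\chi})\longrightarrow R:=C_{*}(\M;\FF^{\chi}).
\]
Both are graded by signature, and hence by the \emph{rank} $n=p+q$. A subscript on an algebra or module denotes rank, so that $S_{0}=R_{0}=\FF$. All tensor products below are derived, and are computed by bar constructions. For a complex $M$ graded by rank, we write
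\[
M\succeq\varphi\quad\text{if}\quad H_{d}(M_{n})=0\ \text{ whenever }d<\varphi(n).
\]

The base points of $B\UU(1,0)$ and $B\UU(0,1)$ are commuting $0$-cycles $\sigma_{+}$ and $\sigma_{-}$. Let $A\subset S$ be the polynomial algebra on those $\sigma_{\pm}$ for which $\chi$ is trivial on the corresponding group. Explicitly, for $\chi=1,\chi_{+},\chi_{-},\chi_{+}\chi_{-}$ we have
\[
A=\FF[\sigma_{+},\sigma_{-}],\quad\FF[\sigma_{-}],\quad\FF[\sigma_{+}],\quad\FF
\]
respectively. Left and right multiplication by a generator $\sigma$ of $A$ differ by conjugation by a permutation matrix on which $\chi$ is trivial. Thus $\sigma$ is central in $H_{*}(S)$ and in $H_{*}(R)$.

Let $R^{+},R^{-}\subset R$ and $S^{+},S^{-}\subset S$ be the subalgebras with $q=0$ and $p=0$ respectively. Polar decomposition gives a quasi-isomorphism of algebras $R^{+}\otimes R^{-}\to R$. By the splitting principle, each $H_{*}(R^{\pm})$ is a polynomial algebra, with generators in the following bidegrees (rank, degree):
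\begin{equation}\label{eq:table}
\begin{array}{ll}
(1,j\dim_{\RR}\KK),\ j\geq0, & \text{if }\KK\neq\RR\text{ or }\ell=2;\\[1mm]
(1,0)\text{ and }(2,4j),\ j\geq1, & \text{if }\KK=\RR,\ \ell\text{ is odd, and the factor is untwisted};\\[1mm]
(2,4j+2),\ j\geq0, & \text{if the factor is twisted}.
\end{array}
\end{equation}
In particular, $H_{*}(R)$ is free over $A$, and
\begin{equation}\label{eq:top}
R\otimes_{A}\FF\succeq n,\qquad\FF\otimes_{A}R\succeq n.
\end{equation}

On the discrete side, Witt's theorem shows that $\UU(V)$ acts transitively on the ordered orthogonal decompositions of $V=\KK^{p,q}$ with prescribed signatures. The stabilizer is the product of the isometry groups of the summands. Decompositions into $s$ nonzero summands correspond to $(s-2)$-simplices of $\cP(V)$, and merging adjacent summands corresponds to taking faces. As in \cite[\S17]{GKR1}, this identifies the part of signature $(p,q)$ in the bar construction $\FF\otimes_{S}\FF$ with the homotopy orbits of $\widetilde{C}_{*-2}(\cP(V))\otimes\FF^{\chi}$. Proposition \ref{prop:steinberg}(a) then gives
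\begin{equation}\label{eq:bar}
H_{d}\bigl((\FF\otimes_{S}\FF)_{p,q}\bigr)\cong H_{d-n}\bigl(\UU(V)^{\delta};\St(V)\otimes\FF^{\chi}\bigr)\qquad(n\geq1).
\end{equation}

\begin{lem}\label{lem:algebra}
All modules here are graded by nonnegative rank.

\emph{(a)} Let $T$ be $R$ or $S$, and let $M$ and $N$ be right and left dg $T$-modules. Then $M\otimes_{T}N$ has a filtration, finite in each rank, with graded pieces $(M\otimes_{T}\FF)\otimes N_{j}$. It has another with graded pieces $M_{j}\otimes(\FF\otimes_{T}N)$.

\emph{(b)} Suppose that $A$ has $s$ generators, and that each acts locally nilpotently on the homology of a dg $A$-module $M$. If $M\otimes_{A}\FF\succeq\lambda n+c$ with $0<\lambda\leq1$, then $M\succeq\lambda n+c-s(1-\lambda)$.
\end{lem}

\begin{proof}
For (a), filter $N$ (or $M$) by the submodules of rank $\geq j$. The algebra acts on the successive quotients through $T_{0}=\FF$.

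For (b), the case $s=0$ is trivial. Suppose $A=\FF[\sigma]$, and write $M/\sigma$ for the cone of $\sigma$. The exact sequence
\[
H_{d+1}\bigl((M/\sigma)_{n+1}\bigr)\longrightarrow H_{d}(M_{n})\overset{\sigma}{\longrightarrow}H_{d}(M_{n+1})
\]
shows that $\sigma$ is injective if $d+1<\lambda(n+1)+c$. This inequality persists as $n$ increases. Local nilpotence then forces $H_{d}(M_{n})=0$. If $s=2$, note that $\sigma_{+}$ is locally nilpotent on $H_{*}(M/\sigma_{-})$. Apply the one-variable case first to $M/\sigma_{-}$ and then to $M$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}

Let $E$ be the cone of $S\to R$, regarded as a left $S$-module. Its homology in signature $(p,q)$ is $\E_{*}(\UU(p,q);\chi)$. Let $C$ be the part of positive rank in the right $R$-module $\FF\otimes_{S}R$. Then
\begin{equation}\label{eq:C}
\FF\otimes_{S}E\simeq C,\qquad C\otimes_{R}\FF\simeq\mathrm{fib}\bigl(\FF\otimes_{S}\FF\overset{\beta}{\longrightarrow}\FF\otimes_{R}\FF\bigr).
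\end{equation}
In Steps 1--3 we assume that $\chi=1$.

\vspace{2mm}
$\underline{\text{Step 1}}:$ \emph{We have $C\otimes_{R}\FF\succeq n+1$.} We must show that, in rank $n$, the map $\beta$ is surjective on homology in degrees $\leq n+1$ and injective in degrees $\leq n$.

Consider the bar spectral sequence
\[
\Tor^{H_{*}(R^{+})}(\FF,\FF)\Longrightarrow H_{*}(\FF\otimes_{R^{+}}\FF).
\]
Its $E^{2}$-term is an exterior algebra on the suspensions of the generators in \eqref{eq:table}. So it vanishes when degree is less than rank. In degrees at most one more than the rank, it is spanned by $1$ and $[\sigma_{+}]$, except when $\KK=\RR$ and $\ell=2$. In that case there are also the classes $[y]$ and $[\sigma_{+}|y]+[y|\sigma_{+}]$, where $y$ generates $H_{1}(BO(1);\FF_{2})$.

All these classes lift to the $E^{2}$-term for $S^{+}$, because $O(1)$ is discrete and $\sigma_{+}$ is central. The lifts are permanent cycles, since they have bar length at most $2$ and bar length $0$ occurs only in rank $0$. The same applies to $R^{-}$. Surjectivity of $\beta$ now follows from the K\"unneth formula and the algebra map $S^{+}\otimes S^{-}\to S$.

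By \eqref{eq:bar} and Proposition \ref{prop:steinberg}(b), the source of $\beta$ has no homology in degrees $\leq n$, except possibly in degree $n$ when $p,q\leq1$. There it has dimension at most one. It surjects onto a nonzero group, containing $1$, $[\sigma_{+}]$, $[\sigma_{-}]$ or $[\sigma_{+}]\otimes[\sigma_{-}]$ according to the signature. This proves injectivity.

\vspace{2mm}
$\underline{\text{Step 2}}:$ \emph{We have $C\succeq n+1$.} Write $C\otimes_{A}\FF\simeq C\otimes_{R}(R\otimes_{A}\FF)$. Step 1, \eqref{eq:top} and Lemma \ref{lem:algebra}(a) give $C\otimes_{A}\FF\succeq n+1$. By Lemma \ref{lem:algebra}(b), it remains to check that each generator $\sigma$ of $A$ is locally nilpotent on $H_{*}(C)$.

Let $R[\sigma^{-1}]$ be the telescope of right multiplication by $\sigma$, which is a left $S$-module. We need $\FF\otimes_{S}R[\sigma^{-1}]$ to be acyclic. Its first-quadrant bar spectral sequence begins with
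\[
\Tor^{H_{*}(S)}\bigl(\FF,H_{*}(R)[\sigma^{-1}]\bigr).
\]
The central element $\sigma$ acts by zero on the first argument and invertibly on the second. So these groups vanish.

\vspace{2mm}
$\underline{\text{Step 3}}:$ \emph{We have $E\succeq n+1$.} We first prove, by induction on the rank, that
\begin{equation}\label{eq:induction}
\FF\otimes_{A}E\succeq n+1\qquad\text{and}\qquad\FF\otimes_{A}S\succeq n.
\end{equation}
Both are clear in rank $0$. By Lemma \ref{lem:algebra}(a) and \eqref{eq:C}, the part of rank $n$ in $\FF\otimes_{A}E\simeq(\FF\otimes_{A}S)\otimes_{S}E$ is filtered with graded pieces
\[
(\FF\otimes_{A}S)_{j}\otimes C_{n-j},\qquad0\leq j<n.
\]
By induction and Step 2, these have no homology below degree $n+1$. This is the first assertion in rank $n$. The second follows from it, from \eqref{eq:top}, and from the exact sequence
\[
H_{d+1}(\FF\otimes_{A}E)\longrightarrow H_{d}(\FF\otimes_{A}S)\longrightarrow H_{d}(\FF\otimes_{A}R).
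\]

Now Corollary \ref{cor:stable} says exactly that $\sigma_{-}$ is locally nilpotent on $H_{*}(E)$. Changing the sign of the form gives the same for $\sigma_{+}$. Lemma \ref{lem:algebra}(b) and \eqref{eq:induction} yield $E\succeq n+1$, which is part (a) of the theorem.

\vspace{2mm}
$\underline{\text{Step 4}}:$ \emph{Identity components.} Let $\KK=\RR$ and $\pi:=\pi_{0}O(p,q)$. By Shapiro's lemma, $\E_{*}(SO_{0}(p,q))$ is the relative homology for $O(p,q)$ with coefficients in $\FF[\pi]$. If $\ell=2$, this module is an iterated extension of trivial modules, and (b) follows from (a). If $\ell$ is odd, it is a sum of characters, so it remains to treat the twisted case.

In ranks $\leq2$ the groups have abelian identity components. Thus $E$ is acyclic in these ranks, by the solvable case of the conjecture \cite{Mi}, and so are $C$ and $C\otimes_{R}\FF$. In rank $n\geq3$, the table \eqref{eq:table} shows that $\FF\otimes_{R}\FF$ has no homology in degrees $\leq n$. By \eqref{eq:bar}, $\FF\otimes_{S}\FF$ has none in degrees $<n$. Hence $C\otimes_{R}\FF\succeq n$, and the argument of Step 2 gives $C\succeq n$. Since $C$ is acyclic in ranks $\leq2$, we obtain
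\[
C\succeq\tfrac{2}{3}n+1.
\]

The induction of Step 3 now yields $\FF\otimes_{A}S\succeq\frac{2}{3}n$ and $\FF\otimes_{A}E\succeq\frac{2}{3}n+1$. The algebra $A$ has at most one generator. If there is one, it is locally nilpotent on $H_{*}(E)$ by the twisted part of Corollary \ref{cor:stable}, after changing the sign of the form if necessary. Lemma \ref{lem:algebra}(b) gives $E\succeq\frac{2}{3}n+\frac{2}{3}$, proving (b). \qed

\begin{rem}
The loss in part (b) comes from the twisted coinvariants in \eqref{eq:bar}. For $q=0$, these form the reduction modulo $\ell$ of the scissors congruence group of $S^{n-1}$ modulo suspensions (see \cite{Du}). We do not know how to prove that this group is divisible for all $n$.
\end{rem}

\subsection*{Appendix to $\S4$: proof of Proposition \ref{prop:steinberg}}

We may assume $n\geq2$. Call a tuple of vectors \emph{generic} if each of its nonempty subtuples has an invertible Gram matrix. Generic tuples form a semi-simplicial set. For $k\leq n-2$, barycentric subdivision gives a chain map to $\cP(V)$,
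\[
\sd(v_{0},\ldots,v_{k}):=\sum_{\tau}\mathrm{sgn}(\tau)\,\bigl(V_{\tau,0}\subset\cdots\subset V_{\tau,k}\bigr),
\]
where $\tau$ runs over permutations and $V_{\tau,i}$ is the span of $v_{\tau(0)},\ldots,v_{\tau(i)}$. A generic basis has an \emph{apartment class} $[v_{1},\ldots,v_{n}]\in\St(V)$, given by the same sum with the last member of each flag omitted. It depends only on the lines through the $v_{i}$. Up to a sign depending only on $n$, it equals $\sd\,\partial(v_{1},\ldots,v_{n})$.

Let $z$ be a reduced $k$-cycle of $\cP(V)$. Choose vectors $w_{W}\in W$, for $W=V$ and for each $W$ occurring in $z$, so that every flag of $z$ with $V$ appended gives a generic tuple. For a single flag this is a nonempty real Zariski-open condition, as one sees by choosing orthogonal non-isotropic vectors. So a general choice works for all the flags at once.

Let $z'$ be the cycle of tuples obtained from $z$ by replacing each $W$ with $w_{W}$. The nondegenerate nonzero subspaces contained in a given vertex of $\cP(V)$ form a cone. The acyclic carrier theorem therefore shows that $z$ is homologous to $\sd(z')$. Moreover, $z'$ bounds its cone with vertex $w_{V}$. If $k<n-2$, we can apply $\sd$ to this cone, which proves (a).

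If $k=n-2$, homologous cycles are equal. Writing $z=\sum_{F}m_{F}F$ with $F=(W_{1}\subset\cdots\subset W_{n-1})$, we obtain
\begin{equation}\label{eq:subdivide}
z=\sum_{F}m_{F}\,[w_{W_{1}},\ldots,w_{W_{n-1}},w_{V}].
\end{equation}
This holds for any choice of the $w_{W}$ making these bases generic. We use it to prove (b) in three stages.

\vspace{2mm}
$\underline{\text{Case 1}}$: \emph{A real basis of constant sign.} Let $\KK=\RR$. Call a tuple \emph{very general} if its Gram entries on and above the diagonal are algebraically independent over $\QQ$. Suppose $u_{1},\ldots,u_{n}$ is a very general basis whose vectors are all positive or all negative. We claim that its apartment class vanishes in the coinvariants.

Rescale so that $\langle u_{i},u_{i}\rangle=\varepsilon\in\{\pm1\}$ for all $i$. The off-diagonal Gram entries remain algebraically independent. Let $c$ be the vector with $\langle u_{i},c\rangle=1$ for all $i$. For $I\subset\{1,\ldots,n\}$, let $c_{I}$ be its orthogonal projection to the span of $\{u_{i}\}_{i\in I}$, and put $\mu_{I}:=\langle c_{I},c_{I}\rangle$.

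The number $\mu_{I}$ is a rational function over $\QQ$ of the off-diagonal entries, and equals $\varepsilon|I|$ when they all vanish. Hence $\mu_{I}\neq\mu_{J}$ for $I\subsetneq J$, including $I=\emptyset$. Along a chain of subsets, the successive differences of the $c_{I}$ are therefore orthogonal and non-isotropic. So the resulting tuples are generic, and \eqref{eq:subdivide} gives
\[
[u_{1},\ldots,u_{n}]=\sum_{\tau}\mathrm{sgn}(\tau)\,[c_{\{\tau(1)\}},c_{\{\tau(1),\tau(2)\}},\ldots,c].
\]
Reflection in the non-isotropic vector $u_{i}-u_{j}$ exchanges $c_{\{i\}}$ and $c_{\{j\}}$. It fixes every $c_{I}$ with $I\supset\{i,j\}$. Thus the terms for $\tau$ and $\tau\circ(12)$ cancel in the coinvariants.

\vspace{2mm}
$\underline{\text{Case 2}}$: \emph{All real classes.} Changing the sign of the form if necessary, assume $p\geq1$. For $b\geq0$, let $\mathcal{F}_{b}\subset\St(V)$ consist of the cycles involving no negative definite subspace of dimension greater than $b$, and put $\mathcal{F}_{-1}=0$. The apartment class of a generic basis with at most $b$ negative vectors lies in $\mathcal{F}_{b}$.

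Apply \eqref{eq:subdivide} to $z\in\mathcal{F}_{b}$, choosing $w_{W}$ positive whenever $W$ is not negative definite. We may also arrange that all the bases are very general. Indeed, for each flag, Gram--Schmidt shows that the image of the Gram map on $W_{1}\times\cdots\times W_{n-1}\times V$ contains an open set of symmetric matrices. So only countably many proper algebraic subsets have to be avoided. It follows that $\mathcal{F}_{b}/\mathcal{F}_{b-1}$ is generated by classes of very general bases
\[
(x_{1},\ldots,x_{b},v_{1},\ldots,v_{n-b}),
\]
where the $x_{j}$ span a negative definite space $N$ and each $v_{i}$ is positive.

Write $v_{i}=u_{i}+\sum_{j}\lambda_{ij}x_{j}$ with $u_{i}\in N^{\perp}$. For a real matrix $t=(t_{ij})$, put
\[
v_{i}(t):=u_{i}+\sum_{j}t_{ij}\lambda_{ij}x_{j}.
\]
If all the $t_{ij}$ are equal and lie in $[0,1]$, then each $v_{i}(t)$ is positive. Since positivity is an open condition, we can pass from $t=(1)$ to $t=(0)$ through finitely many rational matrices, changing one entry at a time and keeping every $v_{i}(t)$ positive.

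All the bases $(x,v(t))$ met on the way are generic. To see this, note that their principal Gram minors are rational functions over $\QQ$ of the original Gram entries, and that these functions take the value $1$ at the identity matrix.

Each move replaces a positive vector $v$ by a positive vector $v'=v+\lambda x_{j}$. If $\lambda\neq0$, we have the usual relation among apartments
\[
[v,x_{j},\ldots]-[v',x_{j},\ldots]=[v,v',\ldots].
\]
The basis on the right is generic, because each of its subsets spans the same space as a subset of one of the other two bases. It has only $b-1$ negative vectors. Consequently
\[
[x_{1},\ldots,x_{b},v_{1},\ldots,v_{n-b}]\equiv[x_{1},\ldots,x_{b},u_{1},\ldots,u_{n-b}]\pmod{\mathcal{F}_{b-1}}.
\]

Shuffling flags defines an $O(N)\times O(N^{\perp})$-equivariant product
\[
\St(N)\otimes\St(N^{\perp})\longrightarrow\St(V),
\]
with the convention $\St(0)=\ZZ$. The right-hand side of the last congruence is the product of $[x]$ and $[u]$. The tuple $x$ is very general and negative. The tuple $u$ is positive, and is very general because its Gram matrix is a Schur complement of the original one. By Case 1, the product vanishes in the coinvariants unless $b\leq1$ and $n-b\leq1$.

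In the exceptional case $V$ has signature $(1,1)$, and $(x_{1},u_{1})$ is an orthogonal basis. Any two such pairs of lines are conjugate under $O(V)$. Induction on $b$ now proves (b) for $\KK=\RR$.

\vspace{2mm}
$\underline{\text{Case 3}}$: \emph{$\KK=\CC$ or $\HH$.} In \eqref{eq:subdivide}, take $w_{W}$ to be the orthogonal projection to $W$ of a single vector $w\in V$. For general $w$, the differences $w_{W'}-w_{W}$ along each flag are non-isotropic (allowing $W=0$), so all the bases are generic.

Their Gram matrices are real, since $\langle w_{W},w_{W'}\rangle=\langle w_{W},w_{W}\rangle$ for $W\subset W'$. Thus each term of \eqref{eq:subdivide} comes from $\St(V_{\RR})$, for a real form $V_{\RR}$ of $V$ of signature $(p,q)$. All such real forms are conjugate under $\UU(V)$. Hence $\St(V_{\RR})_{O(V_{\RR})}\to\St(V)_{\UU(V)}$ is surjective, and Case 2 applies. \qed

\section{Simple Lie groups of large dimension}\label{sec:simple}

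We recall the following facts from \cite{Mi}. The homotopy fiber $\Phi(\mathfrak{g})$ of $BG^{\delta}\to BG$ depends, up to homotopy, only on the Lie algebra $\mathfrak{g}$ of $G$. A short exact sequence of Lie algebras gives a fibration of these spaces, and a direct sum gives a product. If $\mathfrak{g}$ is solvable, then $\Phi(\mathfrak{g})$ is $\FF$-acyclic.

By the relative Serre spectral sequence, the condition
\begin{equation}\label{eq:fiber}
\widetilde{H}_{j}(\Phi(\mathfrak{g});\FF)=0\quad\text{for all }j<m
\end{equation}
implies that $\E_{d}(G)=0$ for $d\leq m$. The converse holds when $G$ is connected, since $BG$ is then simply connected.

\begin{cor}\label{cor:algebras}
Let $G$ be a Lie group with finitely many components. If its Lie algebra is $\mathfrak{su}(p,q)$ or $\mathfrak{sp}(p,q)$, then \eqref{eq:milnor} is an isomorphism in degrees $<p+q$. If its Lie algebra is $\mathfrak{so}(p,q)$, then \eqref{eq:milnor} is an isomorphism in degrees $\leq\frac{2}{3}(p+q-1)$, and in degrees $<p+q$ when $\ell=2$.
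\end{cor}

\begin{proof}
Apply Theorem \ref{thm:main} to the connected groups $U(p,q)$, $Sp(p,q)$ and $SO_{0}(p,q)$. In the first case, use that $\Phi(\mathfrak{su}(p,q))$ is a retract of $\Phi(\mathfrak{u}(p,q))$.
\end{proof}

\begin{thm}\label{thm:finite}
For each $d$ there is a finite set $\Sigma_{d}$ of real simple Lie algebras with the following property. Let $G$ be a Lie group with finitely many components, and suppose that no simple factor of $\mathfrak{g}/\mathrm{rad}(\mathfrak{g})$ belongs to $\Sigma_{d}$. Then \eqref{eq:milnor} is an isomorphism in degrees $\leq d$, for every prime $\ell$.
\end{thm}

\begin{proof}
By the facts just recalled, it suffices to establish \eqref{eq:fiber} with $m=d+1$, for all $\ell$ and all but finitely many simple $\mathfrak{g}$. Apart from finitely many exceptional algebras, the real simple Lie algebras fall into ten families.

Seven of these are covered by known results, with ranges independent of $\ell$. For $\mathfrak{sl}_{n}(\RR)$, $\mathfrak{sl}_{n}(\CC)$ and $\mathfrak{sl}_{n}(\HH)$, the comparison map is an isomorphism in the limit $n\to\infty$ by \cite{Su,SY}. For $\mathfrak{sp}_{2n}(\RR)$, $\mathfrak{sp}_{2n}(\CC)$, $\mathfrak{so}^{*}(2n)$ and $\mathfrak{so}_{n}(\CC)$, the same holds by \cite{Ka1,Ka2}. In each degree, the integral homology of the corresponding connected matrix groups made discrete is independent of $n$ for large $n$; see \cite{Es}, and \cite{Ca} for $SO_{n}(\CC)$.

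The other three families are $\mathfrak{so}(p,q)$, $\mathfrak{su}(p,q)$ and $\mathfrak{sp}(p,q)$. The proof of Corollary \ref{cor:algebras} gives \eqref{eq:fiber} for these as soon as $p+q\geq\frac{3}{2}d+1$. This leaves only finitely many signatures.
\end{proof}

\end{document}
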